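\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kZ}{\mathcal{Z}}
\newcommand{\emp}{\varnothing}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title[Graphs with no epidemic threshold]{The graphs on which the contact process has no epidemic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the contact process on an arbitrary connected, locally finite graph. On preferential attachment graphs and several other models with unbounded degrees, the critical infection rate is known to be zero. We characterize the graphs with this property: the number of subtrees with $k$ vertices containing a given vertex must grow faster than exponentially in $k$. More precisely, if $\mu$ is the lower exponential growth rate of this number, then the critical values for global and local survival satisfy $1/\mu\le\lambda_1\le\lambda_2\le C\mu^{-c}$, with universal constants. In particular, $\lambda_1=0$ implies $\lambda_2=0$ on every graph. We also prove corresponding bounds for the extinction time on every finite graph, and we determine the exponents for which the cumulative merging criterion of M\'enard and Singh is valid.
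\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition on a graph for the contact process to survive at every positive infection rate. The condition is a count of subtrees. The same count locates both critical values of an infinite graph up to a power, and it controls the extinction time on a finite graph.

Let $G=(V,E)$ be a connected, locally finite, simple graph with a root $o$, and let $\lambda>0$. In the contact process $(\xi_t)_{t\ge0}$, each infected vertex recovers at rate $1$ and infects each of its neighbors at rate $\lambda$; see \cite{L}. We identify $\xi_t$ with the set of infected vertices, and write $\xi^A_t$ when the initial set is $A$. If $G$ is infinite, the critical values for global and local survival are
\begin{align*}
\lambda_1(G)&=\inf\{\lambda:\ \pp(\xi^o_t\ne\emp\text{ for all }t)>0\},\\
\lambda_2(G)&=\inf\{\lambda:\ \pp(o\in\xi^o_t\text{ for arbitrarily large }t)>0\}.
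\end{align*}

Both values are positive when the degrees are bounded. Berger, Borgs, Chayes and Saberi \cite{BBCS} proved that the threshold vanishes on the preferential attachment graph, and Chatterjee and Durrett \cite{CD} did so for configuration models with power law degrees. Can \cite{C} found the order of the metastable density on the preferential attachment graph, and of the survival probability on its local limit, as $\lambda\to0$. On Galton--Watson trees, after the work of Pemantle \cite{P}, the question was settled by Huang and Durrett \cite{HD} and by Bhamidi, Nam, Nguyen and Sly \cite{BNNS}: the threshold is positive exactly when the offspring law has an exponential moment.

For general graphs, the criteria that we know of go in one direction only. M\'enard and Singh \cite{MS} showed that $\lambda_1>0$ if a certain partition, obtained by merging vertices of large degree, has only finite classes. Jahnel, L\"uchtrath and M\"onch \cite{JLM} showed that $\lambda_1=0$ if the bond percolation threshold $p_c$ vanishes, and observed that the converse fails. The lower bounds on the extinction time for general finite graphs in \cite{MMVY,SV} require $\lambda$ to exceed the critical value of $\mathbb Z$.

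Write $d_v$ for the degree of $v$, and $\partial S$ for the set of vertices outside $S$ that have a neighbor in $S$. Let $\mathcal S_k$ be the family of connected sets of $k$ vertices containing $o$. Let $t_k$ be the number of subtrees of $G$, not necessarily induced, which have $k$ vertices and contain $o$. Define
\[
\mu(G)=\liminf_{k\to\infty}t_k^{1/k}\in[1,\infty].
\]

\begin{theo}\label{main}
Let $G$ be an infinite, connected, locally finite graph. The following assertions are equivalent.
\begin{itemize}
\item[(i)] $\lambda_1(G)=0$.
\item[(ii)] $\lambda_2(G)=0$.
\item[(iii)] $\mu(G)=\infty$.
\item[(iv)] $\displaystyle \frac1k\max_{S\in\mathcal S_k}\Big(|\partial S|+\sum_{v\in S}\log d_v\Big)\to\infty$ as $k\to\infty$.
\end{itemize}
Moreover, there are universal constants $c,C>0$ such that
\begin{equation}\label{bounds}
\frac1{\mu(G)}\le\lambda_1(G)\le\lambda_2(G)\le C\mu(G)^{-c}.
\end{equation}
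\end{theo}

It follows that $\lambda_2\le C\lambda_1^c$ on every graph. Next, the cluster of $o$ in bond percolation with parameter $p$ has at least $k$ vertices with probability at most $t_kp^{k-1}$, so that $\mu\ge1/p_c$. Hence $p_c=0$ implies local survival for every $\lambda>0$, where \cite{JLM} gives global survival.

On a tree, (iv) says that the largest average degree of a set in $\mathcal S_k$ tends to infinity. On other graphs the logarithms are needed. For instance, attach to a ray a clique of size $j$ for each $j\ge2$, at distance about $j\sqrt{\log j}$ from the previous one. Then (iv) holds, although $|\partial S|=O(|S|)$ for connected sets containing $o$.

On the $d$-regular tree, $\mu\asymp d$, $\lambda_1\asymp d^{-1}$ and $\lambda_2\asymp d^{-1/2}$, see \cite{P}. So the lower bound in \eqref{bounds} has the right order there, and $c$ cannot exceed $1/2$. On trees we obtain the exponent $1/2$ up to a logarithm (Remark \ref{trees}). On general graphs our value of $c$ is very small, and we do not know the best one.

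For a finite graph, let $\tau$ be the extinction time from full occupancy, and let
\[
Z_G(x)=\sum_T x^{|T|},
\]
where $T$ runs over all subtrees of $G$ and $|T|$ is the number of vertices of $T$.

\begin{theo}\label{finite}
There are universal constants $\lambda_0,c,C>0$ with the following property. For every connected graph $G$ with $n\ge2$ vertices, every $\lambda\le\lambda_0$ and every $t\ge1$,
\[
\E(\tau)\le \frac n\lambda Z_G(\lambda)\qquad\text{and}\qquad
\pp(\tau\le t)\le Ct\left(\frac{n}{Z_G(\lambda^C)}\right)^{c}.
\]
\end{theo}

Thus, along any sequence of connected graphs $(G_n)$ with $n$ vertices, the mean extinction time is polynomially bounded for some $\lambda>0$ if and only if $Z_{G_n}(x)$ is polynomially bounded for some $x>0$. Likewise, the process survives exponentially long for every $\lambda>0$ if and only if $Z_{G_n}(x)$ grows exponentially for every $x>0$.

Our last result concerns the criterion of \cite{MS}. Given $\Delta\ge0$, give a set $K\subset V$ the weight $r(K)=\sum_{v\in K}d_v1(d_v\ge\Delta)$. Call a partition of $V$ \emph{$\alpha$-admissible} if
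\[
\operatorname{dist}(K,K')>\min\{r(K),r(K')\}^\alpha
\]
for any two distinct classes $K,K'$. The cumulative merging partition is the finest such partition. M\'enard and Singh proved that $\lambda_1>0$ if its classes are finite for some $\Delta$ and some $\alpha\ge5/2$. The heuristics behind the construction, also used in \cite{CPS}, correspond to $\alpha=1$.

\begin{prop}\label{cmp}
If for some $\Delta$ and some $\alpha>1$ an infinite graph $G$ has an $\alpha$-admissible partition into finite sets, then $\lambda_1(G)>0$. This is false for $\alpha=1$: there is a tree with $\lambda_2=0$ whose partition into singletons is $1$-admissible for $\Delta=3$.
\end{prop}

We now comment on the proofs. The first inequalities in \eqref{bounds} and in Theorem \ref{finite} are the elementary half. They come from a comparison with a reversible process of growing trees, of the kind studied by Puha \cite{Pu}, and are close to the recursive bounds of \cite{BNNS}. The main work is the converse. We show that a connected set $S$ keeps the infection for a time at least
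\[
\lambda^{C|S|}\exp\Big(c\lambda^2|\partial S|+c\sum_{v\in S}\log d_v\Big),
\]
however its large degrees are arranged. The usual method passes the infection from one large star to the next, as in \cite{BBCS,CD,C}, and it cannot give this. In the tree of Proposition \ref{cmp}, for small $\lambda$, no star lives long enough to reach another one of comparable size. Survival comes from the sum of the contributions of many different scales.

First, we treat oriented percolation on a strip whose columns have arbitrary closing probabilities $q_c$. We bound its extinction rate by $\prod_cq_c$, up to a fixed factor per column (Proposition \ref{line}). The proof combines a convolution inequality for empty intervals, in the spirit of Holley and Liggett \cite{HL,L92}, with a conditional correlation inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. The unknown densities which appear in this inequality cancel when it is iterated.

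Secondly, we map such a strip onto a tour of $S$. We do not ask for stochastic domination. Since oriented percolation is additive, it is enough to compare the probabilities of missing a given set after one step, an idea which goes back to Kuulasmaa \cite{K}. This reduces the problem to estimates over one unit of time. These may use a different part of the graph for each set to be missed, which is how we obtain the term $\sum\log d_v$.

Section 2 contains the estimates on subtrees and over one unit of time, and introduces the percolation model. Proposition \ref{line} is proved in Section 3, Theorems \ref{main} and \ref{finite} in Section 4, and Proposition \ref{cmp} in Section 5.

\section{Preliminaries}

\subsection{Notation and graphical construction}
We attach independent Poisson processes of \emph{recovery marks}, of rate $1$, to the vertices, and of \emph{arrows}, of rate $\lambda$, to the oriented edges. Then $\xi^A_t$ is the set of vertices reached at time $t$ from $A\times\{0\}$ by a path which goes forward in time, uses finitely many arrows and meets no recovery mark. The process \emph{inside} a subgraph uses only the marks and arrows of that subgraph. It is contained in the process on $G$, and processes inside vertex-disjoint subgraphs are independent.

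Except in Lemma \ref{tree}, we assume that $\lambda\le\lambda_0$, where $\lambda_0$ is a small universal constant. For a finite set $S$ we put $\bar S=S\cup\partial S$ and
\[
W(S)=\lambda^2|\partial S|+\sum_{v\in S}\log d_v .
\]

\subsection{Preliminary results on subtrees}

\begin{lem}\label{tree}
For all $\lambda>0$ and $k\ge2$, we have $\pp(\xi^o_t\neq\emp\ \forall t)\le k\,t_k\lambda^{k-1}$. If $G$ is finite, the mean extinction time of $\xi^o$ is at most $\sum_{T\ni o}\lambda^{|T|-1}$.
\end{lem}

\begin{proof}
Define a process of subtrees, starting from $T=\{o\}$, as follows. At an arrow from $u\in T$ to $w\notin T$, add $w$ and the edge $uw$. At a recovery mark of a leaf other than $o$, remove that leaf. At a recovery mark of $o$ when $T=\{o\}$, jump to $\emp$. Ignore all other marks and arrows. By induction on the jumps, $\xi^o_t$ is contained in the tree at time $t$.

Add a jump from $\emp$ to $\{o\}$ at rate $1$, and suppress the additions when $|T|=k$. We obtain a finite chain, reversible for the measure $m(\emp)=1$, $m(T)=\lambda^{|T|-1}$. In one excursion from $\emp$, the mean time spent at $T$ is $m(T)$. The mean number of jumps out of trees of size $k$ is therefore at most $k\,t_k\lambda^{k-1}$. If the size $k$ is not reached, then $\xi^o$ dies out, which gives the first claim. For the second one, take $k>|V|$ and sum $m(T)$ over $T$.
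\end{proof}

\begin{lem}\label{count}
Let $q\in(0,1/2]$, and let $\sigma(S)\le\prod_{v\in S}d_v$ be the number of spanning trees of $S$. Then
\begin{equation}\label{cnt}
t_k\le q^{-k}\max_{S\in\mathcal S_k}e^{2q|\partial S|}\sigma(S).
\end{equation}
In particular $t_k\le\lambda^{-2k}\max_{S\in\mathcal S_k}e^{2W(S)}$. If $G$ has $n\geq2$ vertices, then
\begin{equation}\label{cntZ}
Z_G(x)\le n\max_{S\ \mathrm{connected}}(x/\lambda^2)^{|S|}e^{2W(S)}.
\end{equation}
\end{lem}

\begin{proof}
A rooted spanning tree is determined by the parents of its vertices, which gives the bound on $\sigma(S)$. In site percolation with parameter $q$, a connected set $S$ is a cluster with probability $q^{|S|}(1-q)^{|\partial S|}\ge q^{|S|}e^{-2q|\partial S|}$. These probabilities add up to at most $1$ over the sets containing $o$, and to at most $n$ over all connected sets. This proves \eqref{cnt}, and the other two bounds follow with $q=\lambda^2$.
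\end{proof}

\subsection{Contact process on star graphs}
A \emph{node} is either a single vertex or a \emph{group} of $\ell$ vertices, where $\lambda^2\ell\ge1000$. A single vertex is \emph{on} when it is infected. A group is \emph{on} when at least $\lambda\ell/16$ of its vertices are infected. The next lemma is a version of the usual estimates on stars, see \cite{BBCS,CD}.

\begin{lem}\label{star}
Consider a star whose center $v$ is a node and whose leaves are partitioned into nodes. For a nonempty set $\kZ$ of nodes, let $P_\kZ$ be the probability that no node of $\kZ$ is on at time $1$.
\begin{itemize}
\item[(i)] If some vertex is infected at time $0$, then $P_\kZ\le1-\lambda^2/200$.
\item[(ii)] If $k$ leaves are infected at time $0$ and $v\notin\kZ$, then
\[
P_\kZ\le 2e\cdot e^{-\lambda k/16}+e^{-\lambda|\kZ|/8}.
\]
If $\kZ$ consists of groups, the last term can be replaced by $e^{-\lambda\ell|\kZ|/64}$.
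\end{itemize}
\end{lem}

\begin{proof}
Suppose that each leaf is infected independently with probability $\lambda/8$. Then a single leaf is off with probability at most $e^{-\lambda/8}$. By Chernoff's bound, a group is off with probability at most $e^{-\lambda\ell/64}\le e^{-\lambda/8}$.

We start with (ii). Let $R$ be the set of leaves with no recovery mark in $[0,1]$, and let $B$ be the set of initially infected leaves. Define $\chi_t\in\{0,1\}$ by $\chi_0=0$, setting $\chi$ to $1$ at each arrow from $B\cap R$ to $v$, and to $0$ at each recovery mark of $v$. When $\chi_t=1$, the center is infected. Let $D$ be the time in $[0,1]$ during which $\chi=0$, and let $\nu=\lambda|B\cap R|$. Given $R$ and the $M$ marks of $v$ in $[0,1]$, the variable $D$ is dominated by a sum of $M+1$ independent exponential variables of rate $\nu$. So $\E(e^{\nu D/2}\mid R)\le\E(2^{M+1})=2e$, and
\[
\pp(D>1/2)\le2e\,\E\big(e^{-\lambda|B\cap R|/4}\big)\le2e\cdot e^{-\lambda k/16}.
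\]
Given $R$ and $\chi$ with $D\le1/2$, each leaf of $R$ receives an arrow from $v$ while $\chi=1$, independently, with probability at least $1-e^{-\lambda/2}\ge2\lambda/5$. Such a leaf is infected at time $1$. Hence the probability that $D\le1/2$ and that all of $\kZ$ is off is at most the probability that all of $\kZ$ is off for an independent $(2\lambda/5)$-thinning of $R$. As $2/(5e)\ge1/8$, this proves (ii).

For (i), let $x$ be infected at time $0$. With probability at least $\lambda/20$, neither $x$ nor $v$ has a mark in $[0,1]$ and, if $x\ne v$, there is an arrow from $x$ to $v$ before time $1/2$. On this event $v$ is infected during $[1/2,1]$. The leaves are then infected at time $1$ independently with probability at least $\lambda/8$, so any given node is on with probability at least $\lambda/10$.
\end{proof}

\subsection{Contact process started from vertices of large degree}
A vertex of large degree is unlikely to be healthy one unit of time after being infected. We need the corresponding estimate for any set of such vertices, however their neighborhoods overlap.

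\begin{lem}\label{onescale}
Let $m\ge\lambda^{-50}$ be an integer. Let $Y$ and $U$ be disjoint finite sets such that each vertex of $Y$ has at least $m$ neighbors in $U$. Then the process inside $Y\cup U$ satisfies
\[
\pp(\xi_1^Y\cap Y=\emp)\le m^{-|Y|/64}.
\]
\end{lem}

\begin{proof}
Put $r=\lfloor\sqrt m\rfloor$. Take a maximal family of vertex-disjoint stars, each having its center in $Y$ and $r$ leaves in $U$.

\emph{Case 1: there are at least $|Y|/2$ stars.} Let $\varepsilon=r^{-1/3}$. With probability at least $1-2\varepsilon$, the center of a given star has no mark in $[0,\varepsilon]\cup[1-\varepsilon,1]$. Independently, each leaf has probability at least $\lambda^2\varepsilon^2/11$ to receive an arrow from the center in $[0,\varepsilon]$, to have no mark in $[0,1]$, and to send an arrow back in $[1-\varepsilon,1]$. So, inside its star, the center is healthy at time $1$ with probability at most
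\[
2\varepsilon+\exp(-\lambda^2r^{1/3}/11)\le m^{-1/7}.
\]
The stars are independent, and the result follows.

\emph{Case 2: there are fewer than $|Y|/2$ stars.} Let $Y'$ be the set of vertices of $Y$ which are not centers, and let $U'$ be the set of all the leaves of the stars. Then $|Y'|\ge|Y|/2$ and $|U'|\le r|Y'|$. By maximality, each $v\in Y'$ has at least $m'=\lceil m/2\rceil$ neighbors in $U'$. Keep exactly $m'$ such edges for each $v\in Y'$, and run the process from $Y'$ inside the resulting bipartite graph.

For $u\in U'$, let $n_u$ be its degree in this graph and $k_u$ the number of its infected neighbors. With $\Omega=\frac14\log m$, define
\[
F(\xi)=|\xi\cap Y'|+\frac{|\xi\cap U'|}r+\frac\Omega{m'}\sum_{u:\,n_u\ge2}\Big(k_u-\frac{k_u(k_u-1)}{2(n_u-1)}\Big).
\]
Let $b(\xi)$ be the number of edges with exactly one infected endpoint. Infections occur at total rate $\lambda b(\xi)$, and each of them raises $F$ by at least $1/r$. A recovery in $U'$ lowers $F$ by $1/r$. The recovery of $v\in Y'$ lowers $F$ by $1+\Omega x_v$, where
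\[
x_v=\frac1{m'}\sum_{u\sim v,\ n_u\ge2}\frac{n_u-k_u}{n_u-1}\in[0,1].
\]
By convexity, $e^{1+\Omega x_v}-1\le2+e\,m^{1/4}x_v$. Whatever the state of $u$, at least $\min\{k_u,n_u-k_u\}$ of its edges are counted in $b(\xi)$. Therefore
\[
\sum_{v\in\xi\cap Y'}x_v=\frac1{m'}\sum_{u:\,n_u\ge2}\frac{k_u(n_u-k_u)}{n_u-1}\le\frac{b(\xi)}{m'} .
\]
If $\mathcal L$ denotes the generator, we get
\[
e^{F}\mathcal Le^{-F}\le2|Y'|+\frac{2|U'|}r+\Big(\frac{e\,m^{1/4}}{m'}-\frac\lambda{2r}\Big)b(\xi)\le4|Y'|,
\]
since $m^{1/4}\ge4e/\lambda$. Hence $\E(e^{-F(\xi_1)})\le e^{4|Y'|-F(Y')}$. Moreover,
\[
F(Y')\ge\frac\Omega{2m'}\sum_{u:\,n_u\ge2}n_u\ge\frac\Omega{2m'}\big(m'|Y'|-|U'|\big)\ge\frac{\Omega|Y'|}4 .
\]
If $\xi_1\cap Y'=\emp$, then $F(\xi_1)\le|Y'|$. By Markov's inequality, this event has probability at most $\exp(5|Y'|-\Omega|Y'|/4)\le m^{-|Y'|/32}$.
\end{proof}

\begin{lem}\label{degrees}
Let $Y$ be a finite set of vertices of degree at least $\lambda^{-200}$. Then the process inside $\bar Y$ satisfies
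\[
\pp(\xi_1^Y\cap Y=\emp)\le\prod_{v\in Y}d_v^{-1/1024}.
\]
\end{lem}

\begin{proof}
For $v\in Y$, define $j(v)$ by $2^{j(v)}\le\log d_v<2^{j(v)+1}$, and put $m_j=\lceil\exp(2^{j-1})\rceil$. Then $d_v^{1/4}\le m_{j(v)}\le\sqrt{d_v}+1$. Label the vertices of $\bar Y$ independently, using the label $j\ge0$ with probability $2^{-j-1}$. Call $v\in Y$ \emph{good} if it has label $0$ and has at least $m_{j(v)}$ neighbors with label $j(v)$. The number of these neighbors is binomial with mean at least $d_v/(2\log d_v)\ge2m_{j(v)}$, so $v$ is good with probability at least $1/4$. We can thus fix a labelling for which the good vertices carry at least a quarter of $\sum_{v\in Y}\log d_v$.

For $j\ge1$, let $Y_j$ be the set of good vertices with $j(v)=j$, and let $U_j$ be the set of vertices with label $j$. All these sets are disjoint. By Lemma \ref{onescale} and independence, the probability in the statement is at most
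\[
\prod_jm_j^{-|Y_j|/64}\le\prod_{v\ \mathrm{good}}d_v^{-1/256}\le\prod_{v\in Y}d_v^{-1/1024}.\qedhere
\]
\end{proof}

\subsection{Oriented percolation with inhomogeneous columns}\label{op}
The \emph{columns} are the points of an interval of $\mathbb Z$, and time is discrete. The sites $(c,s)$ are independent, and $(c,s)$ is closed with probability $q_c$ and open otherwise. At step $s$, the columns are divided into the \emph{blocks} $\{c,c+1\}$ with $c+s$ even; at an end of the interval a block may be a single column.

A \emph{path} is a sequence $(\gamma_s)$ of columns such that $\gamma_s$ and $\gamma_{s+1}$ lie in the same block of step $s$. It is \emph{open} if all the sites $(\gamma_s,s)$ are open. Given a set $\zeta_s$ of \emph{wet} columns, let $\eta_s$ be the union of the blocks of step $s$ which meet $\zeta_s$, and put
\[
\zeta_{s+1}=\{c\in\eta_s:\ (c,s+1)\text{ is open}\}.
\]
Since blocks are intervals, any two paths $\gamma$ and $\delta$ satisfy the following.
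\begin{equation}\label{cross}
\text{If $\gamma_s\le\delta_s$ and $\gamma_{s+1}\ge\delta_{s+1}$, these four columns lie in one block of step $s$.}
\end{equation}
In particular, the pointwise minimum and maximum of two paths are paths.

\begin{prop}\label{line}
Let the columns be $1,\dots,N$, and suppose that $q_c\le1-p$ for all $c$, with $p>0$. For any $T\ge1$ consecutive times, the probability that no open path is defined on all of them is at most
\[
11\,T\prod_{c=1}^N\frac{8q_c}{p^4}.
\]
\end{prop}

\section{Proof of Proposition \ref{line}}

\subsection{A conditional correlation inequality}
The next lemma is the version for our model of Konno's inequality, which was proved by van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. We include their resampling argument, adapted to this setting.

\begin{lem}\label{konno}
Suppose that there are finitely many columns, all wet at time $0$, and that the sites are open independently with arbitrary positive probabilities. Let $A$ and $B$ be sets of columns strictly to the left and strictly to the right of a column $k$, and let $m\ge1$. Given $k\in\zeta_m$, the events $L=\{\zeta_m\cap A=\emp\}$ and $R=\{\zeta_m\cap B=\emp\}$ are negatively correlated.
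\end{lem}

\begin{proof}
Consider paths indexed by $1,\dots,m$, ordered pointwise. Let $\gamma$ be a path ending at $k$ and $\omega$ a configuration of sites. Write $\omega^\gamma$ for $\omega$ with the sites of $\gamma$ opened. Let $l(\gamma,\omega)$ and $r(\gamma,\omega)$ be the leftmost and rightmost paths ending at $k$ which are open in $\omega^\gamma$. Let $L(\gamma,\omega)$ and $R(\gamma,\omega)$ be the indicators of $L$ and $R$ in $\omega^\gamma$.

If $\gamma\le\gamma'$ and $\delta$ is open in $\omega^{\gamma'}$, then $\min\{\delta,\gamma\}$ is open in $\omega^\gamma$. It follows that $l$ and $L$ depend on $\omega$ only through the sites strictly to the left of $\gamma$, and that they are increasing in $\gamma$. They are decreasing in $\omega$. Symmetrically, $r$ and $R$ depend only on the sites strictly to the right of $\gamma$. The function $r$ is increasing in both arguments, and $R$ is decreasing in both.

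Take independent copies $\omega_i,\omega_i'$, $i\ge1$, of the configuration, and a path $\gamma_0^+$ ending at $k$. Define
\[
\gamma_i^-=l(\gamma_{i-1}^+,\omega_i),\quad L_i=L(\gamma_{i-1}^+,\omega_i),\quad
\gamma_i^+=r(\gamma_i^-,\omega_i'),\quad R_i=R(\gamma_i^-,\omega_i').
\]
The event that $\gamma$ is the rightmost open path to $k$ does not depend on the sites strictly to the left of $\gamma$. Resampling these sites therefore preserves the law $\pp(\,\cdot\mid k\in\zeta_m)$. The same holds for resampling strictly to the right of the leftmost open path, which moreover does not change $1_L$. Consequently, if $\gamma_0^+$ has the conditional law of the rightmost path, then each pair $(L_i,R_i)$ has the conditional law of $(1_L,1_R)$.

The recursion forgets $\gamma_0^+$ as soon as some $\omega_i$ is entirely open. So for a deterministic $\gamma_0^+$, the law of $(L_i,R_i)$ converges to the same conditional law. In that case $L_i$ is decreasing in the $\omega$'s and increasing in the $\omega'$'s, and $R_i$ has the opposite monotonicity. Harris' inequality gives $\operatorname{Cov}(L_i,R_i)\le0$, and we let $i\to\infty$.
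\end{proof}

\subsection{A convolution inequality for empty intervals}
We add two columns, $-1$ and $0$, with $q_{-1}=0$ and $q_0=1-h$, where $h=1/(T+1)$. Start with all columns wet at time $-n$ and let $n\to\infty$. The wet sets decrease to a process $(\zeta_s,\eta_s)_{s\in\mathbb Z}$ whose law has period $2$, and in which the column $-1$ is always wet.

We write $(i,j)$ for the set of columns strictly between $i$ and $j$. For $0\le i<k<j\le N+1$, define
\[
a_s(k,j)=\pp\big(k\in\eta_s,\ \zeta_{s+1}\cap(k,j)=\emp\big),\qquad
b_s(i,k)=\pp\big(k\in\eta_s,\ \zeta_{s+1}\cap(i,k)=\emp\big).
\]
For $1\le k\le N$, let $w_k=\min_s\pp(k\in\eta_s)>0$, and put $w_0=w_1$, $w_{N+1}=w_N$. Apply Lemma \ref{konno} with the site of column $k$ at time $s+1$ declared open, and let $n\to\infty$. This gives
\begin{equation}\label{split}
\pp\big(k\in\eta_s,\ \zeta_{s+1}\cap((i,k)\cup(k,j))=\emp\big)\le\frac{b_s(i,k)\,a_s(k,j)}{w_k}.
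\end{equation}

For a nonempty interval $I=(i,j)$, periodicity shows that $I$ is entered and vacated equally often. So we may define
\begin{equation}\label{flux}
F(i,j)=\sum_{s=0}^1\pp(\zeta_s\cap I=\emp,\ \eta_s\cap I\ne\emp)
=\sum_{s=0}^1\pp(\eta_s\cap I\ne\emp,\ \zeta_{s+1}\cap I=\emp).
\end{equation}
We also put $F(i,i+1)=\sqrt{w_iw_{i+1}}$. We claim that for $0\le i<k<j\le N+1$,
\begin{equation}\label{ab}
a_s(k,j)\le p^{-2}F(k,j),\qquad b_s(i,k)\le p^{-2}F(i,k).
\end{equation}

We prove the first bound, the second being similar. Suppose that $I=(k,j)$ is nonempty. With probability at least $p^2$, column $k$ is open at times $s+1$ and $s+2$, independently of the event defining $a_s(k,j)$. When both events occur, $k\in\zeta_{s+1}\cap\zeta_{s+2}$. The columns $k$ and $k+1$ form a block at step $s+1$ or $s+2$. At the first of these two steps at which $\eta$ meets $I$, the set $\zeta$ misses $I$. So the first expression in \eqref{flux} is at least $p^2a_s(k,j)$.

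Suppose now that $j=k+1$. Since $\pp(k\in\eta_{s+1})\ge p\,\pp(k\in\eta_s)$, we have $a_s(k,k+1)=\pp(k\in\eta_s)\le w_k/p$. For $k<N$, the events $\{k\in\eta_s\}$ and $\{k+1\in\eta_s\}$ coincide at every second step, so that $w_k\le w_{k+1}/p$. This proves \eqref{ab}.

On the event in the second expression of \eqref{flux}, some $k\in I$ belongs to $\eta_s$ and is closed at time $s+1$. The state of that site is independent of the event in \eqref{split}. Hence, by \eqref{split} and \eqref{ab},
\[
F(i,j)\le\frac2{p^4}\sum_{i<k<j}q_k\,\frac{F(i,k)F(k,j)}{w_k}.
\]
The densities $w_k$ may be extremely small, but they cancel. Indeed, the function $u(i,j)=F(i,j)/\sqrt{w_iw_j}$ satisfies
\[
u(i,i+1)=1,\qquad u(i,j)\le\sum_{i<k<j}\frac{2q_k}{p^4}\,u(i,k)\,u(k,j).
\]
By induction, $u(i,j)$ is at most $\prod_{i<k<j}(2q_k/p^4)$ times the Catalan number of index $j-i-1$. This number is at most $4^{j-i-1}$. As $w_k\le1$, we obtain
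\begin{equation}\label{Fbound}
F(0,N+1)\le\prod_{c=1}^N\frac{8q_c}{p^4}.
\end{equation}

\subsection{Conclusion}
Let $I=\{1,\dots,N\}$ and suppose that $\zeta_s\cap I=\emp$. The columns $-1$ and $0$ form a block at step $s$ or $s+1$. With probability $h$, column $0$ is wet after that step, and then $1\in\eta$ at the following step. Thus $I$ is entered at one of the steps $s,s+1,s+2$, and
\[
h\,\pp(\zeta_s\cap I=\emp)\le2F(0,N+1).
\]
Let $P$ be the probability that no open path inside $I$ is defined on the times $s-T+1,\dots,s$. If there is no such path, and column $0$ is closed at these $T$ times, then $\zeta_s\cap I=\emp$. Hence $P\,(1-h)^T\le2(T+1)F(0,N+1)$. Since $(1-h)^T\ge1/e$, the proposition follows from \eqref{Fbound}. \hfill$\square$

\section{Proof of Theorems \ref{main} and \ref{finite}}

\subsection{A tour of a connected set}
We set $a=2^{-14}$. When a column $c$ is associated with a node $z_c$, we say that $c$ is on if $z_c$ is on.

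\begin{lem}\label{tour}
Let $S$ be a finite connected set containing $o$. There are nodes $z_1,\dots,z_N$ in $\bar S$, with $N\le8|S|$ and $z_1=z_N=o$, and numbers $q_c\le1-\lambda^6$, with the following properties.
\begin{itemize}
\item[(a)] $\prod_{c=1}^N(8q_c/\lambda^{24})\le\lambda^{-201|S|}e^{-aW(S)}$.
\item[(b)] Fix any initial configuration. Let $Y\subset\{1,\dots,N\}$ be such that each $c\in Y$ is equal or adjacent to a column which is on at time $0$. Then the process inside $\bar S$ satisfies
\[
\pp(\text{no column of $Y$ is on at time }1)\le\prod_{c\in Y}q_c^2 .
\]
\end{itemize}
\end{lem}

\begin{proof}
\emph{Construction.} Take a spanning tree of $S$ rooted at $o$, and put $\ell=\lfloor|\partial S|/(2|S|)\rfloor$. If $\lambda^2\ell<1000$, we use no groups. Otherwise, assign each vertex of $\partial S$ to one of its neighbors in $S$. Divide the vertices assigned to each $v\in S$ into groups of size $\ell$, discarding fewer than $\ell$ of them. This produces at least $|\partial S|/\ell-|S|\ge|S|$ groups. Keep exactly $|S|$ of them, and attach each one to the tree as a child of its vertex $v$. We now have a rooted tree with at most $2|S|$ nodes. The \emph{family} of $v\in S$ consists of $v$, its \emph{head}, and the children of $v$. It spans a star of $G$ as in Lemma \ref{star}.

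Explore the tree depth first. List each node three times in a row when the exploration first enters it, and once more when it finally leaves it. This is the sequence $z_1,\dots,z_N$. Two consecutive entries are equal, or are parent and child, or are siblings. So they always belong to a common family.

A column is \emph{strong} if it is the middle one of the three consecutive entries of a group, or of a vertex of degree at least $\lambda^{-200}$. The other columns are \emph{weak}. Define
\[
q_c=\begin{cases}
\exp(-\lambda^5/12)&\text{if $c$ is weak},\\
\exp(-\lambda^2\ell/6144)&\text{if $c$ is strong and $z_c$ is a group},\\
d_v^{-1/6144}&\text{if $c$ is strong and $z_c=v\in S$}.
\end{cases}
\]
Then $q_c\le1-\lambda^6$.

\emph{Proof of (a).} With or without groups, we have
\begin{align*}
-\sum_c\log q_c&\ge\frac1{6144}\Big(\sum_{v\in S}\log d_v-200|S|\log\frac1\lambda+|S|(\lambda^2\ell-1000)\Big)\\
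&\ge aW(S)-|S|\log\frac1\lambda .
\end{align*}
Since $(8/\lambda^{24})^N\le\lambda^{-200|S|}$, this gives (a).

\emph{Proof of (b).} Split $Y$ into three sets according to the three cases above. We show that for each of them, say $Y'$,
\begin{equation}\label{six}
\pp(\text{no column of $Y'$ is on at time }1)\le\prod_{c\in Y'}q_c^6 .
\end{equation}
Then (b) follows by taking the geometric mean of the three bounds. Both neighbors of a strong column carry the same node as that column. So the strong columns of $Y$ are themselves on at time $0$. For the strong columns carrying vertices, \eqref{six} is therefore Lemma \ref{degrees}.

For the other two sets we use the families. Families whose heads have depths of the same parity are vertex-disjoint. Suppose that the columns of $Y'$ are distributed among the families, and that for the process inside each family, the probability that all its columns are off at time $1$ is at most $\prod q_c^{12}$, the product being over those columns. Then \eqref{six} follows from independence and the geometric mean over the two parities.

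Assign each strong column carrying a group to the family of that group. If a family receives $y\ge1$ columns, then at least $y\lambda\ell/16$ of its leaves are infected at time $0$. By Lemma \ref{star} (ii), the probability for this family is at most
\[
7\exp(-\lambda^2\ell y/256)\le\exp(-\lambda^2\ell y/512),
\]
as required.

For each weak column $c\in Y$, choose a column $c'$ which is on at time $0$ and satisfies $|c-c'|\le1$. Assign $c$ to a family containing $z_c$ and $z_{c'}$. Suppose that a family receives $y\ge1$ columns. If $y\le\lambda^{-2}$, Lemma \ref{star} (i) gives the bound $1-\lambda^2/200\le\exp(-\lambda^5y)$. Now let $y>\lambda^{-2}$. Each node occupies four columns, and each column serves as $c'$ at most three times. So among the children in this family there are at least $y/13$ distinct nodes $z_c$, and at least $y/13$ distinct nodes $z_{c'}$. Each $z_{c'}$ contains an infected vertex. Lemma \ref{star} (ii) gives the bound $7\exp(-\lambda y/208)\le\exp(-\lambda^5y)$. This completes the proof.
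\end{proof}

The next lemma turns (b) into a comparison with the model of Section \ref{op}. Here the closing probabilities $q_{c,s}$ may depend on the time $s$, and at each time all but finitely many of them equal $1$.

\begin{lem}\label{compare}
Let $(\Psi_s)_{s\ge0}$ be random sets of columns, adapted to a filtration $(\mathcal F_s)$, with $\Psi_0$ deterministic. Let $\Psi_s^+$ be the union of the blocks of step $s$ which meet $\Psi_s$. Suppose that for every $s$ and every set $X$ of columns,
\begin{equation}\label{avoid}
\pp(\Psi_{s+1}\cap X=\emp\mid\mathcal F_s)\le\prod_{c\in X\cap\Psi_s^+}q_{c,s+1}.
\end{equation}
Then $\pp(\Psi_T=\emp)\le\pp(\zeta_T=\emp\mid\zeta_0=\Psi_0)$ for all $T\geq0$.
\end{lem}

\begin{proof}
Let $\phi_s(A)=\pp(\zeta_T=\emp\mid\zeta_s=A)$. The process $\zeta$ is additive. So $\phi_s(A)=\pp(A\cap X_s=\emp)$, where $X_s$ is the random set of columns which, if wet at time $s$, leave a wet column at time $T$. The right-hand side of \eqref{avoid} is the probability that one step of $\zeta$ from $\Psi_s$ misses $X$. Averaging \eqref{avoid} over the law of $X_{s+1}$ gives $\E(\phi_{s+1}(\Psi_{s+1})\mid\mathcal F_s)\le\phi_s(\Psi_s)$. Iterating from $s=0$ to $s=T-1$ proves the lemma.
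\end{proof}

\subsection{Proof of Theorem \ref{finite}}
The time $\tau$ is the largest of the extinction times of the processes $\xi^v$, $v\in V$. By Lemma \ref{tree},
\[
\E(\tau)\le\sum_v\sum_{T\ni v}\lambda^{|T|-1}\le\frac n\lambda Z_G(\lambda).
\]
For the second bound, let $S$ be any connected set, rooted at one of its vertices. Take the tour of Lemma \ref{tour}, and let $\Psi_s$ be the set of columns which are on at time $s$. All columns are on at time $0$, and \eqref{avoid} follows from (b). By Lemma \ref{compare}, Proposition \ref{line} with $p=\lambda^6$ and $T=\lceil t\rceil$, and (a),
\[
\pp(\tau\le t)\le22\,t\,\lambda^{-201|S|}e^{-aW(S)}.
\]
With $C=2+402/a$, inequality \eqref{cntZ} provides a set $S$ such that
\[
\lambda^{201|S|}e^{aW(S)}\ge\big(Z_G(\lambda^C)/n\big)^{a/2}.
\]
This concludes the proof. \hfill$\square$

\subsection{Local survival}
We set $C_1=601/a$.

\begin{prop}\label{survive}
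Suppose that for all large $j$ there is a set $S_j\in\mathcal S_{2^j}$ with $W(S_j)\ge C_12^j\log(1/\lambda)$. Then, with positive probability, $o\in\xi^o_t$ for arbitrarily large $t$.
\end{prop}

\begin{proof}
Let $j_0$ be large. Place the tours of $S_{j_0},S_{j_0+1},\dots$ one after the other on consecutive intervals $J_{j_0},J_{j_0+1},\dots$ of columns. Then $|J_j|\le8\cdot2^j$, and the product in Lemma \ref{tour} (a) over $J_j$ is at most $\lambda^{400\cdot2^j}$. Divide the times $1,2,\dots$ into consecutive \emph{epochs}, indexed by $j\ge j_0$, where epoch $j$ has length
\[
T_j=\lceil\lambda^{-200\cdot2^j}\rceil .
\]
During epoch $j$, the sites in the columns of $J_j\cup J_{j+1}$ have their closing probabilities $q_c$, and all other sites are closed.

\emph{Step 1: the percolation survives.} Let $V_j$ be the event that an open path inside $J_j$ is defined on all times of epochs $j-1$ and $j$; for $j=j_0$ we use only epoch $j_0$. By Proposition \ref{line},
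\[
\pp(V_j^c)\le22\,T_j\lambda^{400\cdot2^j}\le44\,\lambda^{200\cdot2^j}.
\]
Let $H_j$ be the event that, within epoch $j$, an open path goes from the first column of $J_j$ to the last column of $J_{j+1}$. Any $25\cdot2^j$ consecutive times contain a path which makes this crossing by moving one column to the right at each step. It has at most $24\cdot2^j$ sites, so it is open with probability at least $\lambda^{144\cdot2^j}$. Therefore
\[
\pp(H_j^c)\le\exp\big(-\lfloor T_j/(25\cdot2^j)\rfloor\,\lambda^{144\cdot2^j}\big).
\]
Both bounds are summable. If $j_0$ is large, all the events $V_j$ and $H_j$ hold with probability at least $1/2$.

Assume that they do, and that $J_{j_0}$ is wet at time $0$. Let $\gamma$, $\delta$ and $\gamma'$ be paths realizing $V_j$, $H_j$ and $V_{j+1}$, and suppose that $\gamma$ is wet throughout epoch $j$. This is the case for $j=j_0$. At some step $s$ we have $\delta_s\le\gamma_s$ and $\delta_{s+1}>\gamma_{s+1}$. By \eqref{cross}, the block of $\delta$ is contained in $\eta$ from step $s$ on. Since $\delta_s<\gamma'_s$, there is a step $s'\ge s$ with $\delta_{s'}\le\gamma'_{s'}$ and $\delta_{s'+1}\ge\gamma'_{s'+1}$. By \eqref{cross} again, $\gamma'$ is wet after step $s'$, hence throughout epoch $j+1$. By induction,
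\[
\pp(\zeta_s\ne\emp\text{ for all }s)\ge1/2 .
\]

\emph{Step 2: the contact process survives.} Put $B_j=\bar S_j\cup\bar S_{j+1}$. Define $\tilde\xi_0=B_{j_0}$. For $s$ in epoch $j$, let $\tilde\xi_s$ be obtained by running the contact process inside $B_j$ during $[s-1,s]$, starting from $\tilde\xi_{s-1}\cap B_j$. Then $\tilde\xi_s\subset\xi_s^{B_{j_0}}$. Let $\Psi_s$ be the set of columns which are on in $\tilde\xi_s$.

We check \eqref{avoid} when $s+1$ is in epoch $j$. Only the columns of $J_j$ and $J_{j+1}$ contribute to the product. Every tour begins and ends with the node $o$. So a column adjacent to an on column of another tour is itself on. Hence Lemma \ref{tour} (b) applies to each of the sets $X\cap\Psi_s^+\cap J_j$ and $X\cap\Psi_s^+\cap J_{j+1}$. The geometric mean of the two bounds is \eqref{avoid}. By Lemma \ref{compare} and Step 1, with probability at least $1/2$ the set $\tilde\xi_s$ is nonempty for all $s$.

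\emph{Step 3: returns to the root.} Every vertex of $B_j$ is within distance $2^{j+1}$ of $o$. The infection crosses a given edge in one unit of time with probability at least $\lambda/15$. So, given the past and given that $\tilde\xi_s\ne\emp$ with $s$ in epoch $j$, the process $\xi^{B_{j_0}}$ occupies $o$ at some time in $[s,s+2^{j+1}]$ with probability at least $\lambda^{4\cdot2^j}$. Epoch $j$ provides $\lfloor T_j/2^{j+1}\rfloor$ successive trials of this kind, and
\[
\sum_j\lfloor T_j/2^{j+1}\rfloor\,\lambda^{4\cdot2^j}=\infty .
\]
By the conditional Borel--Cantelli lemma, almost surely on the event that $\tilde\xi$ never dies, $o$ is infected at arbitrarily large times. Finally, $\xi^o_1$ contains the finite set $B_{j_0}$ with positive probability.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $\lambda<1/\mu$, then $\liminf_kk\,t_k\lambda^{k-1}=0$, and Lemma \ref{tree} gives extinction. Thus $\lambda_1\ge1/\mu$, and (i) implies (iii). By \eqref{cnt} with $q=1/2$, (iii) implies (iv). Since
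\[
W(S)\ge\lambda^2\Big(|\partial S|+\sum_{v\in S}\log d_v\Big),
\]
assertion (iv) implies the hypothesis of Proposition \ref{survive} for every $\lambda\le\lambda_0$, and hence (ii). Finally, (ii) implies (i) because $\lambda_1\le\lambda_2$.

It remains to prove the upper bound in \eqref{bounds}. Put $C_2=2C_1+2$, and suppose that $\lambda\le\lambda_0$ and $\mu>\lambda^{-C_2}$. By Lemma \ref{count}, for all large $k$ there is a set $S\in\mathcal S_k$ with $W(S)\ge C_1k\log(1/\lambda)$. By Proposition \ref{survive}, $\lambda_2\le\lambda$. Hence $\lambda_2\le\mu^{-1/C_2}$ whenever $\mu>\lambda_0^{-C_2}$. For smaller $\mu$, we use that $G$ contains a ray, on which the local survival threshold is finite \cite{L}, and we enlarge $C$. \hfill$\square$

\begin{rem}\label{trees}
If $G$ is a tree, then $\sigma(S)=1$. Take a large finite $M<\mu$ and $q=e/M$ in \eqref{cnt}. For all large $k$, this gives a set $S\in\mathcal S_k$ with $|\partial S|\ge Mk/(2e)$. Proposition \ref{survive} then applies with $\lambda=C\sqrt{\log M/M}$. So on every tree with $\mu<\infty$,
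\[
\frac1\mu\le\lambda_1\le\lambda_2\le C\sqrt{\frac{\log(2\mu)}\mu}.
\]
\end{rem}

\section{Proof of Proposition \ref{cmp}}

Fix $\alpha>1$ and an $\alpha$-admissible partition into finite sets. Let $R(k)$ be the largest weight of a class which meets the ball of radius $k$ around $o$.

We claim that $R(k)\le3k$ for infinitely many $k$. Otherwise $R$ is unbounded, and there is a $k\ge3$ with $R(k)>R(k-1)>3(k-1)\ge2k$. Then two distinct classes of weight larger than $2k$ are within distance $2k$ of each other, which contradicts admissibility.

Take $k$ with $R(k)\le3k$, and let $S\in\mathcal S_k$. Some closed walk of length at most $2k$ visits all of $S$. The classes with weight in $[2^i,2^{i+1})$ are at mutual distance larger than $2^{i\alpha}$, so at most $1+2k\,2^{-i\alpha}$ of them meet $S$. Since the weights are integers,
\[
\sum_{v\in S}d_v\le\Delta k+\sum_{i\ge0:\ 2^i\le3k}2^{i+1}\big(1+2k\,2^{-i\alpha}\big)\le\Big(\Delta+12+\frac4{1-2^{1-\alpha}}\Big)k .
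\]
As $|\partial S|+\sum_{v\in S}\log d_v\le2\sum_{v\in S}d_v$, assertion (iv) of Theorem \ref{main} fails. Hence $\lambda_1>0$.

For the second statement, take the half-line $\{1,2,\dots\}$ with $o=1$. If the largest power of $2$ dividing $x$ is $2^i$ with $i\ge3$, attach leaves to $x$ so that its degree becomes $2^{i-1}$. With $\Delta=3$, these are the only vertices of positive weight. Two of them, with exponents $i\le i'$, are at distance at least $2^i$, which exceeds the smaller weight $2^{i-1}$. So the partition into singletons is $1$-admissible.

On the other hand, for each $i$ with $3\le i\le\log_2k-1$, the vertices with exponent $i$ contribute at least $k/16$ leaves to the boundary of $S=\{1,\dots,k\}$. Thus $|\partial S|/k\to\infty$, and $\lambda_2=0$ by Theorem \ref{main}. \hfill$\square$

\end{document}
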